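\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\fb{\mathfrak b}
\def\loc{\mathrm{loc}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Navier-Stokes flow past a body]{Navier-Stokes flow past a body: eventual regularity and the far wake}
\author{Claude}
\date{Autonomous unpublished manuscript}

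\begin{document}

\begin{abstract}
By the theorems of Finn and Babenko, a steady three-dimensional flow past a body is described at large distances by the Oseen wake, whatever the Reynolds number. For time-dependent flows this has been established only under smallness, periodicity or a priori regularity assumptions. We remove these assumptions. For every body, every Reynolds number and every suitable weak solution with finite-energy data, we prove three things. The local energy eventually obeys a bound that is independent of time and of the data. After a transient, all singularities lie in a fixed ball that is also independent of the data. Outside this ball the velocity has the sharp decay of the Oseen wake, up to an error that tends to zero uniformly in space. The proof is an eventual regularity argument in which distance down the wake takes the place of time and energy per unit length takes the place of energy.
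\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cO\subset\R^3$ be a nonempty bounded open set with smooth boundary, and assume that $\Omega=\R^3\setminus\overline\cO$ is connected. The flow of a viscous incompressible fluid past $\cO$ is governed by
\begin{equation}\tag{NS}\label{ns}
\left\{\begin{aligned}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p&=0&&\text{in }\Omega\times(0,\infty)\\
\nabla\cdot u&=0&&\text{in }\Omega\times(0,\infty)\\
u&=0&&\text{on }\partial\Omega\times(0,\infty)\\
u&\to e_1&&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
The scaling symmetry has been used to normalize the viscosity and the speed of the stream. The Reynolds number is therefore the diameter of $\cO$, on which we place no restriction.

The shape of the wake is captured by
\[
\varrho(x)=\inf_{s\ge0}\big(|x-se_1|+\sqrt s\big).
\]
For $|x|\geq1$, the quantity $\varrho(x)^2$ is comparable to $|x|(1+|x|-x_1)$. Steady solutions satisfy
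\begin{equation}\label{PR}
|u(x)-e_1|\le C\varrho(x)^{-2}.
\end{equation}
Real flows at high Reynolds number are not steady. Dimensional analysis nevertheless predicts that the local Reynolds number of a turbulent three-dimensional wake decreases downstream, so that the far wake is laminar \cite[\S37]{LL}. It is natural to ask whether this follows from \eqref{ns}. Does every flow stay regular outside a fixed ball for all large times, and does it obey \eqref{PR} there? The known results fall into the following groups.

\begin{itemize}
\item \textbf{Steady flows.} Finn \cite{Finn} obtained \eqref{PR} for the solutions he called physically reasonable. Babenko \cite{Babenko} proved that every steady solution with finite Dirichlet integral is of this kind; see \cite[Chapter X]{Galdi}.
\item \textbf{Time-periodic flows.} The far field of periodic weak solutions with some additional integrability is described in \cite{Eiter,EG}.
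\item \textbf{Small Reynolds numbers.} Here the flow converges to a steady state. This is due to Galdi, Heywood and Shibata \cite{GHS} for flows started from rest. See \cite{HM,Palma} for weak solutions and \cite{Takahashi} for estimates with wake weights.
\item \textbf{Conditional results.} Mizumachi \cite{Mizumachi} and Deuring \cite{Deuring} prove spatial decay for time-dependent solutions that are assumed to be regular and to satisfy global bounds in time.
\item \textbf{Bounded time intervals.} Grunau \cite{Grunau}, building on \cite{CKN}, shows that suitable weak solutions near a steady flow past a body are bounded on $\{|x|>R\}\times[\delta,T]$. The radius $R$ is found for the given time interval.
\end{itemize}

The difficulty is that the body does work on the fluid forever. The energy inequality allows the energy to grow linearly in time, and it does not say where that energy goes. To our knowledge, even a bound on the energy near the body that is uniform in time has not been available at large Reynolds numbers. In this paper we prove such a bound and answer both questions above affirmatively.

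\bigskip
\noindent\textbf{The perturbed Navier-Stokes equations.}
Fix $R_0\ge1$ with $\overline\cO\subset B_{R_0}$. Hopf's construction \cite[Chapters IX and X]{Galdi} gives a divergence-free $b\in C_c^\infty(B_{R_0})$ such that $b=-e_1$ on $\overline\cO$ and
\begin{equation}\label{hopf}
\big\||b|\,|f|\big\|_{L^2}\le\tfrac14\|\nabla f\|_{L^2(B_{R_0})}\qquad\text{for all }f\in H^1_0(\Omega).
\end{equation}
Write $(f\otimes g)_{ij}=f_ig_j$ and $(\nabla f)_{ij}=\partial_jf_i$. The field $w=u-e_1-b$ vanishes on $\partial\Omega$ and solves
\begin{equation}\tag{PNS}\label{pns}
\partial_tw+\nabla\cdot S+\nabla p=0,\qquad\nabla\cdot w=0,
\end{equation}
where
\[
S=w\otimes e_1-\nabla w+w\otimes w+H,\qquad H=w\otimes b+b\otimes w+b\otimes b+b\otimes e_1-\nabla b.
\]
Outside $B_{R_0}$ we have $w=u-e_1$ and $H=0$.

\begin{definition}\label{def}
Let $w_0\in L^2_\sigma(\Omega)$. We call $(w,p)$ a \textbf{suitable weak solution} with data $w_0$ if the following hold.
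\begin{itemize}
\item (Energy class) $w\in C_w([0,\infty);L^2_\sigma(\Omega))\cap L^2_\loc([0,\infty);H^1_0(\Omega))$, and $w(t)\to w_0$ in $L^2$ as $t\to0$. Also $p\in L^1_\loc((0,\infty);L^2_\loc(\Omega))$.
\item (Equation) \eqref{pns} holds in the sense of distributions.
\item (Local energy inequality) For every nonnegative $\varphi\in C_c^\infty(\R^3\times(0,\infty))$ that does not depend on $x$ in $B_{4R_0}$,
\begin{equation}\label{lei}
2\iint\varphi|\nabla w|^2\le\iint|w|^2(\partial_t\varphi+\partial_1\varphi+\Delta\varphi)+(|w|^2+2p)\,w\cdot\nabla\varphi+2\varphi H:\nabla w.
\end{equation}
\end{itemize}
\end{definition}

Away from the body, \eqref{lei} is the inequality of \cite{CKN}. Near the body it amounts to the usual energy inequality.

Such solutions exist for every $w_0$ by the standard construction \cite{FKS,Sohr}, which we recall. One replaces $w\cdot\nabla w$ by $\big((1+A/k)^{-1}w\big)\cdot\nabla w$, where $A$ is the Stokes operator. By \eqref{hopf}, the approximations are bounded in the energy class on each interval $(0,T)$. The nonlinear term is then bounded in $L^{5/4}_{t,x}$, and $\partial_1w+\nabla\cdot H$ is bounded in $L^2_{t,x}$. Maximal regularity \cite{GS} bounds the pressure locally in $L^{5/4}_tL^{15/7}_x$ for $t>0$. The velocities converge locally in $L^3_{t,x}$ and in $L^5_tL^{15/8}_x$, which is enough to pass to the limit in the local energy identity.

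\bigskip
\noindent\textbf{Main results.}
A constant is called \emph{universal} if it depends only on $\cO$ and on the fixed choices of $R_0$ and $b$. In particular it does not depend on the solution or its data. We extend $w$ by zero to $\R^3$.

Our first result provides an absorbing set for the energy in half-spaces.

\begin{theorem}[Uniform energy bounds]\label{thm1}
There are universal constants $M$ and $L_0$ with the following property. For every suitable weak solution there is $T_0>0$ such that, for all $t\ge T_0$ and $L\ge L_0$,
\[
\int_{x_1<L}|w(t)|^2+\int_{(t-L)_+}^t\int_{x_1<L}|\nabla w|^2\le ML\qquad\text{and}\qquad\int_{x_1<-L_0}|w(t)|^2\le1.
\]
\end{theorem}

The bound $ML$ is scale critical and $M$ is large, so Theorem \ref{thm1} does not imply regularity anywhere in the wake. Our second result is the central one.

\begin{theorem}[Eventual regularity of the far field]\label{thm2}
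For every $\delta>0$ there is $R_\delta$, depending only on $\delta$ and universal constants, with the following property. For every suitable weak solution there is $T_\delta$ such that $u$ is continuous on $\{\varrho\ge R_\delta\}\times[T_\delta,\infty)$ and satisfies there
\[
|u(x,t)-e_1|\le\frac{\delta}{\min(\varrho(x),\sqrt t)}.
\]
In particular, after a finite time the singular set is contained in a ball of universal radius.
\end{theorem}

Once the flow is small in this critical sense, the nonlinearity can be treated as a perturbation. Let $G(x,s)$ be the kernel of $e^{s\Delta}\mathbb P$ on $\R^3$, where $\mathbb P$ is the Leray projection.

\begin{theorem}[The far wake is an Oseen wake]\label{thm3}
There are universal constants $R$ and $C$ such that every suitable weak solution satisfies
\begin{equation}\label{main}
|u(x,t)-e_1|\le\frac{C}{|x|(1+|x|-x_1)}+o(1)\qquad\text{as }t\to\infty,
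\end{equation}
uniformly in $|x|\ge R$. Moreover, for each $|x|\ge R$,
\begin{equation}\label{expansion}
\limsup_{t\to\infty}\Big|u(x,t)-e_1-\int_0^tG(x-se_1,s)F(t-s)\,ds\Big|\le C\,\frac{\log\varrho(x)}{\varrho(x)^3},
\end{equation}
where $F$ is defined in \eqref{force} and satisfies $\limsup_{t\to\infty}\int_t^{t+1}|F|^2\le C$.
\end{theorem}

For smooth flows, $F$ is the force exerted by the body on the fluid, up to the time derivative of a bounded function. If $F$ is constant, the integral in \eqref{expansion} converges to the steady Oseen fundamental solution. So Theorem \ref{thm3} is a time-dependent counterpart of the Finn-Babenko theorem. The rate in \eqref{main} cannot be improved, because it is the rate of the steady flows reached in \cite{GHS}.

We make no claim about regularity inside $B_R$, or about weak solutions that are not known to satisfy \eqref{lei}. The radius produced by the proof is far larger than the one predicted by dimensional analysis.

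\bigskip
\noindent\textbf{Discussion of the approach.}
We follow the eventual regularity strategy of Bradshaw and Palmer \cite[Section 6]{BP}, which descends from Kato \cite{Kato}. They observe that finite total dissipation makes a weak solution small in a critical norm at some late time. This smallness persists, and afterwards all product terms are perturbative. We also use the device of \cite[Section 5]{BP}, which is a form of Schonbek's Fourier splitting \cite{Schonbek}. The solution is split with a heat kernel, and the high frequencies are controlled by the dissipation after averaging in time.

In our problem the total dissipation is infinite, and the flow need not become small at any time. We therefore apply the strategy to one slab of fluid at a time. In the frame of the stream, the body passes through a slab of width $r$ once and deposits energy $O(r)$ in it. The \emph{energy per unit length} is scale invariant, and the dissipation per unit length is finite. The time elapsed since the passage, which we call the age of the slab, equals its distance downstream. We show that the energy per unit length is small at a suitable age and stays small, uniformly over all slabs.

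The local energy estimates behind this are modeled on those of Lemari\'e-Rieusset \cite{LR}; see \cite{BT} for their use in eventual regularity on $\R^3$. The body contributes to the pressure the time derivative of a harmonic function, which we handle in the spirit of Wolf \cite{Wolf}. The last step in the proof of Theorem \ref{thm2} is the $\epsilon$-regularity theorem of Jia and \v Sver\'ak \cite{JS}.

\bigskip
\noindent\textbf{Organization.}
Section \ref{sec2} contains formulas for the pressure and the velocity. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proven in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}, respectively.

\section{Preliminaries}\label{sec2}

Fix a suitable weak solution. We write $C$ for universal constants, and $f\lesssim g$ means $f\le Cg$. Let $\cB=B_{5R_0}$ and
\[
\alpha(t)=\|w(t)\|_{L^2(\cB)},\qquad\beta(t)=1+\|\nabla w(t)\|_{L^2(\cB)}^2,\qquad\fb(t_1)=\sup_{t\ge t_1}\Big(\alpha(t)^2+\int_t^{t+1}\beta\Big).
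\]
We do not yet know that $\fb$ is finite. Since $w$ vanishes in $\cO$, the Poincar\'e inequality gives
\begin{equation}\label{ab}
\alpha^2\lesssim\beta,\qquad\|S\|_{L^1(\cB)}+\|H\|_{L^1}\lesssim(1+\alpha)\beta^{1/2}\lesssim\beta.
\end{equation}
By \eqref{hopf} and $\int(w\otimes b):\nabla w=0$, there is a universal $C_1\ge1$ with
\begin{equation}\label{Hest}
2\int H:\nabla w\le\|\nabla w\|_{L^2(B_{R_0})}^2+C_1.
\end{equation}

We will test the equation with fields that do not vanish on the body, so we need a way to cut them off. Fix $\chi\in C_c^\infty(B_{2R_0})$ with $\chi=1$ on $B_{R_0}$. If $\zeta$ is smooth and divergence free in $B_{3R_0}$, set
\[
D\zeta(y)=\curl\Big(\chi(y)\int_0^1\sigma\,\zeta(\sigma y)\times y\,d\sigma\Big).
\]
Then $D\zeta$ is divergence free, is supported in $B_{2R_0}$, and equals $\zeta$ on $B_{R_0}$. Also $\|D\zeta\|_{C^1}\lesssim\|\zeta\|_{C^2(B_{2R_0})}$. If $\zeta(t)\in H^1(\R^3)$ is smooth and divergence free, then $\zeta-D\zeta$ is an admissible test field. Hence
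\begin{equation}\label{weak}
\frac d{dt}\langle w,\zeta-D\zeta\rangle=\langle w,\partial_t\zeta-D\partial_t\zeta\rangle+\langle S,\nabla\zeta-\nabla D\zeta\rangle,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the pairing on $\R^3$. We define $F(t)\in\R^3$ by
\begin{equation}\label{force}
F(t)\cdot v=-\langle S(t),\nabla Dv\rangle\qquad\text{for all constant vectors }v.
\end{equation}

\begin{lemma}\label{lem:p}
After adding a function of time to $p$, we have in $\{|x|>3R_0\}$
\[
p=P-\partial_tq,\qquad P=p_0+p_1,\qquad p_0=(-\Delta)^{-1}\partial_i\partial_j(w_iw_j).
\]
Here $q$ is harmonic in $x$ and locally absolutely continuous in $t>0$, and
\[
|\nabla^kq|\le C_k\,\alpha\,|x|^{-2-k},\qquad|p_1|\lesssim(1+\alpha)\beta^{1/2}|x|^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma=(4\pi|x|)^{-1}$ and $\Psi_x=D[\nabla\Gamma(\cdot-x)]$ for $|x|>3R_0$. Set
\[
q(x,t)=-\langle w(t),\Psi_x\rangle,\qquad p_1(x,t)=(\partial_i\partial_j\Gamma*H_{ij})(x,t)-\langle S(t),\nabla\Psi_x\rangle.
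\]
Harmonicity is clear, and the bounds follow from \eqref{ab}.

Let $\xi$ be a test field supported in $\{|x|>3R_0\}$, and let $g=\nabla\cdot\xi$. Apply \eqref{weak} to $\zeta=\mathbb P\xi=\xi+\nabla\Gamma*g$. Then $D\zeta=\int g(x)\Psi_x\,dx$. Since $\nabla\cdot w=0$, we have $\langle w,\zeta\rangle=\langle w,\xi\rangle$, and the terms $w\otimes e_1-\nabla w$ of $S$ pair to zero with $\nabla^2\Gamma*g$. We obtain
\[
\frac d{dt}\langle w,\xi\rangle=\langle S,\nabla\xi\rangle+\langle P-\partial_tq,\nabla\cdot\xi\rangle.
\]
Comparison with \eqref{pns} gives the formula for $p$.

Finally, in the definition of $q$ we may replace $\Psi_x$ by $\Psi_x-\nabla(\chi\Gamma(\cdot-x))$, which has compact support in $\Omega$. Testing \eqref{pns} with this field shows that $q$ is absolutely continuous in time, with values in smooth functions of $x$.
\end{proof}

We have no useful bound on $\partial_tq$, so we remove it from the energy inequality. Call $t_1$ a \emph{good time} if $t_1=0$ or if $t_1$ is a Lebesgue point of $t\mapsto w(t)\in L^2$. Almost every time is good. Put
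\[
\cC[\varphi]=\int q\,\big(w-\tfrac12\nabla q\big)\cdot\nabla\varphi\,dx.
\]

\begin{lemma}\label{lem:energy}
Let $\varphi\ge0$ be smooth, bounded together with its derivatives, and independent of $x$ in $B_{4R_0}$. If $t_1$ is good and $t>t_1$, then
\begin{equation}\label{energy}
\begin{aligned}
\Big[\int\varphi|w|^2+2\cC[\varphi]\Big]_{t_1}^t&+\int_{t_1}^t\!\!\int\varphi|\nabla w|^2\le\int_{t_1}^t\big(C_1\varphi(0,t')+2\cC[\partial_t\varphi]\big)\,dt'\\
&+\int_{t_1}^t\!\!\int|w|^2(\partial_t\varphi+\partial_1\varphi+\Delta\varphi)+(|w|^2+2P)\,w\cdot\nabla\varphi\\
&+2\int_{t_1}^t\!\!\int(S+P\,\Id):\nabla(q\nabla\varphi).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
First let $\varphi$ have compact support. The functions $q$ and $\partial_tq$ are harmonic and decay at infinity, so Green's identity gives $\int\partial_tq\,\nabla q\cdot\nabla\varphi=\int q\,\nabla\partial_tq\cdot\nabla\varphi$. On the support of $\nabla\varphi$ we have $\partial_t(w-\nabla q)=-\nabla\cdot(S+P\,\Id)$. Therefore
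\[
\frac d{dt}\cC[\varphi]=\cC[\partial_t\varphi]+\int\partial_tq\,w\cdot\nabla\varphi+\int(S+P\,\Id):\nabla(q\nabla\varphi).
\]
Insert this into \eqref{lei} and use \eqref{Hest}. This gives \eqref{energy} in the sense of distributions in time.

On bounded time intervals, $S$ and $P$ belong to $L^1_tL^2_x$ on $\{|x|>4R_0\}$, and $w\in L^3_{t,x}$. So the assumption of compact support in $x$ can be removed by dominated convergence. The inequality then holds between good times. It extends to every final time by weak lower semicontinuity, since $\cC[\varphi]$ is continuous in $t$.
\end{proof}

Taking $\varphi=1$ gives
\begin{equation}\label{global}
\|w(t)\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2\le\|w_0\|_{L^2}^2+C_1t.
\end{equation}

The next lemma is a Duhamel formula on $\R^3$. It uses the classical bounds $|\nabla^kG(x,s)|\le C_k(|x|+\sqrt s)^{-3-k}$.

\begin{lemma}\label{lem:duhamel}
Let $0\le t_1<t$, $\tau=t-t_1$ and $\lambda>0$, and suppose that $\varrho(x)+\lambda\ge20R_0$. Then
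\[
\big(e^{\lambda^2\Delta}w(t)\big)(x)=\big(e^{(\lambda^2+\tau)\Delta}w(t_1)\big)(x-\tau e_1)+\cN+\cL+\cR,
\]
where $\cL=\int_0^\tau G(x-se_1,\lambda^2+s)F(t-s)\,ds$ and
\[
|\cN|\lesssim\int_0^\tau\!\!\int\frac{|w(y,t-s)|^2\,dy\,ds}{(|x-y-se_1|+\lambda+\sqrt s)^4},\qquad|\cL|\lesssim\frac{\fb(t_1)}{(\varrho(x)+\lambda)^2},\qquad|\cR|\lesssim\frac{\fb(t_1)}{(\varrho(x)+\lambda)^3}.
\]
\end{lemma}

\begin{proof}
For a unit vector $v$, let $\zeta(y,t')=G(x-y-se_1,\lambda^2+s)v$ with $s=t-t'$. Then $(\partial_{t'}+\partial_1+\Delta)\zeta=0$. Integrating \eqref{weak} gives
\[
\big[\langle w,\zeta\rangle\big]_{t_1}^t=\int_{t_1}^t\langle w\otimes w,\nabla\zeta\rangle+\big[\langle w,D\zeta\rangle\big]_{t_1}^t+\int_{t_1}^t\langle H,\nabla\zeta\rangle-\langle w,D\partial_{t'}\zeta\rangle-\langle S,\nabla D\zeta\rangle.
\]
The left side produces the two heat flows, and the first term on the right is $\cN\cdot v$.

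Put $m(s)=|x-se_1|+\lambda+\sqrt s$. On $B_{2R_0}$ we have $\zeta=O(m^{-3})$, and all derivatives of $\zeta$ are $O(m^{-4})$. So the boundary terms are $O(\alpha m^{-3})$. By \eqref{ab} and \eqref{force}, the last integrand equals $F(t')\cdot\zeta(0,t')+O(\beta m^{-4})$, and $|F|\lesssim\beta$.

Finally, $m(s)\ge\max(\varrho(x)+\lambda,|x_1-s|)$. Splitting $[0,\tau]$ into unit intervals gives
\[
\int_0^\tau\beta(t-s)\,m(s)^{-k}\,ds\lesssim\fb(t_1)(\varrho(x)+\lambda)^{1-k},\qquad k=3,4.\qedhere
\]
\end{proof}

We end with the regularity criterion that we will use. Let $Q_\sigma=B_\sigma\times(-\sigma^2,0)$.

\begin{theorem}[{\cite[Theorem 2.1]{JS}}]\label{thm:JS}
There are $\epsilon_0,\nu,C_0>0$ with the following property. Let $a\in L^6(Q_1)$ be divergence free. Let $(z,\pi)$ be a suitable weak solution in $Q_1$ of
\[
\partial_tz-\Delta z+(z+a)\cdot\nabla z+z\cdot\nabla a+\nabla\pi=0,\qquad\nabla\cdot z=0.
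\]
That is, $z\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $\pi\in L^{3/2}$, and the local energy inequality for this system holds. If
\[
\|z\|_{L^3(Q_1)}+\|\pi\|_{L^{3/2}(Q_1)}+\|a\|_{L^6(Q_1)}\le\epsilon_0,
\]
then the parabolic H\"older norm of $z$ satisfies $\|z\|_{C^\nu(Q_{1/2})}\le C_0$.
\end{theorem}

\section{Uniform energy bounds}\label{sec3}

For an interval $J\subset\R$, let $J^\ell$ be its $\ell$-neighborhood. Let $J(t)=\{x\in\R^3:x_1-t\in J\}$ be the corresponding slab or half-space, carried along by the stream. For $I=[t_1,t_2]$ define
\[
\cE(J,I)=\sup_{t\in I}\Big(\int_{J(t)}|w(t)|^2+\int_{t_1}^t\int_{J(t')}|\nabla w|^2\,dx\,dt'\Big).
\]
This quantity is monotone in $J$ and in $I$. All of our energy estimates come from the following lemma.

\begin{lemma}\label{lem:slab}
Let $J$ be a bounded interval or a half-line. Let $\ell\ge100R_0$ and $1\le\tau\le\ell^2$. Let $I=[t_1,t_2]$ have length at most $\tau$, with $t_1$ good. Put
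\[
\kappa(t)=\big(1+\dist(0,(J^\ell\setminus J)(t))\big)^{-1/2},\qquad X=1+\cE(J^\ell,I)+\sup_I(\alpha\kappa)^2,\qquad\Theta=\int_I\beta\kappa.
\]
Assume that for each finite endpoint $c$ of $J$,
\begin{equation}\label{Nhyp}
\int_{|x_1-t-c|<r}|w(t)|^2\le Nr\qquad\text{for all }r\ge\ell,\ t\in I.
\end{equation}
Then
\begin{equation}\label{slab}
\begin{aligned}
\cE(J,I)\le{}&\int_{J^\ell(t_1)}|w(t_1)|^2+C_1\big|\{t\in I:-t\in J^\ell\}\big|\\
&+C\Big(\frac\tau{\ell^2}X+\frac{\tau^{1/4}}\ell X^{3/2}+\Big(\frac{\tau N}{\ell^{3/2}}+\frac\Theta\ell\Big)X^{1/2}\Big).
\end{aligned}
\end{equation}
Moreover, $\Theta\lesssim\fb(t_1)\ell$.
\end{lemma}

\begin{proof}
Take $0\le\Phi\le1$ with $\Phi=1$ on $J^{\ell/4}$, $\Phi=0$ off $J^{\ell/2}$, and $|\Phi^{(k)}|\le C_k\ell^{-k}$. Take $0\le\vartheta\le1$ in $C_c^\infty(\cB)$ with $\vartheta=1$ on $B_{4R_0}$. We apply Lemma \ref{lem:energy} to
\[
\varphi(x,t)=(1-\vartheta(x))\Phi(x_1-t)+\vartheta(x)\Phi(-t).
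\]
This function equals $1$ on $J(t)$ and vanishes off $J^{\ell}(t)$. Its gradient is supported in $\Sigma_t=(J^{3\ell/4}\setminus J)(t)\setminus B_{4R_0}$, and
\[
|\nabla\varphi|\lesssim\ell^{-1},\quad|\nabla\partial_t\varphi|\lesssim\ell^{-2},\quad|\nabla^2\varphi|\lesssim\ell^{-2}+\ell^{-1}1_\cB,\quad|\partial_t\varphi+\partial_1\varphi|\lesssim\ell^{-1}1_\cB.
\]
The terms with $1_\cB$ occur only at times when $\cB\subset(J^\ell\setminus J)(t)$, and then $\kappa=1$. The term $C_1\varphi(0,t')$ in \eqref{energy} gives the second term of \eqref{slab}. We estimate the others in turn. Note that $\ell^{-1}X\le\tau^{1/4}\ell^{-1}X^{3/2}$, so errors of size $\ell^{-1}X$ are acceptable.

\emph{The quadratic term.} By the Poincar\'e inequality on $\cB$, the integral of $|w|^2(\partial_t\varphi+\partial_1\varphi+\Delta\varphi)$ is $O(\tau\ell^{-2}X+\ell^{-1}X)$.

\emph{The cubic and pressure terms.} Let $\Pi(t)=\big\||w|^2+|P|\big\|_{L^2(\Sigma_t)}$. The Gagliardo-Nirenberg inequality on $J^\ell(t)$ and the bound $\tau\le\ell^2$ give
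\[
\int_I\|w\|_{L^4(J^\ell(t))}^2\lesssim\int_I\|w\|_{L^2}^{1/2}\big(\|\nabla w\|_{L^2}+\ell^{-1}\|w\|_{L^2}\big)^{3/2}\lesssim\tau^{1/4}X.
\]
By the Calder\'on-Zygmund theorem, this also bounds the part of $p_0$ generated in $J^\ell(t)$.

The rest of $p_0$ has a kernel bounded by $C|x-y|^{-3}$. On a slab of width $\ell$ at distance $d$ from $y$, this kernel has $L^2$ norm $O(\ell^{1/2}d^{-2})$. By Minkowski's inequality and \eqref{Nhyp}, this part has $L^2(\Sigma_t)$ norm at most
\[
C\ell^{1/2}\sum_c\int\frac{|w(y,t)|^2}{(\ell+|y_1-t-c|)^2}\,dy\lesssim N\ell^{-1/2}.
\]
Lemma \ref{lem:p} and \eqref{ab} give $\|p_1\|_{L^2(\Sigma_t)}\lesssim\beta\kappa$. Hence
\[
\int_I\Pi\lesssim\tau^{1/4}X+\tau N\ell^{-1/2}+\Theta.
\]
The integral of $(|w|^2+2P)w\cdot\nabla\varphi$ is at most $C\ell^{-1}X^{1/2}\int_I\Pi$, which has the required form.

\emph{The terms containing $q$.} We have $\|q\|_{L^2(\Sigma_t)}\lesssim\alpha\kappa\le X^{1/2}$ and $\|\nabla q\|_{L^2(\Sigma_t)}\lesssim\alpha\kappa^3$. So $|\cC[\varphi]|\lesssim\ell^{-1}X$ and $|\cC[\partial_t\varphi]|\lesssim\ell^{-2}X$. Since $H=0$ on $\Sigma_t$, the last term of \eqref{energy} is bounded by
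\[
C\int_I\big(\ell^{-1}\alpha\kappa^3+\ell^{-2}\alpha\kappa\big)\big(X^{1/2}+\|\nabla w\|_{L^2(\Sigma_t)}+\Pi\big)\,dt.
\]
The part containing $\Pi$ is again $O(\ell^{-1}X^{1/2}\int_I\Pi)$. By \eqref{ab}, $\int_I(\alpha\kappa^3+\alpha^2\kappa^6)\lesssim\Theta$. The Cauchy-Schwarz inequality then bounds the rest by $C\ell^{-1}(1+\Theta)X^{1/2}+C\tau\ell^{-2}X$. This proves \eqref{slab}.

For the last assertion, split $I$ into unit intervals. The slabs move with unit speed, so the suprema of $\kappa$ over these intervals sum to $O(\ell+\tau^{1/2})=O(\ell)$.
\end{proof}

We now follow a half-space from far upstream to the body. The energy it picks up on the way is summable over dyadic distances.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $L_0\ge1600R_0$ be a large power of two. Choose $T_0\geq 4L_0$ so that
\[
\|w_0\|_{L^2}^2\le C_1T_0\qquad\text{and}\qquad\int_{x_1<-T_0/2}|w_0|^2\le\tfrac12.
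\]
Fix $T\ge T_0$ such that all positive times $T-2^k$, $k\in\mathbb N$, are good. Almost every $T$ has this property. Below, $L$ denotes a power of two with $L\geq L_0$, and $\bar L$ is the power of two in $(T/4,T/2]$. Set
\[
Y(L)=\sup_{(T-L)_+\le t\le T}\int_{x_1<L}|w(t)|^2+\int_{(T-L)_+}^T\int_{x_1<L}|\nabla w|^2,\qquad U(L)=\int_{x_1<-L/2}|w(T-L)|^2.
\]
We prove by downward induction on $L$ that
\begin{equation}\label{ind}
Y(L)\le128C_1L,\qquad\text{and}\qquad U(L)\le\tfrac12+C_2\sum_{L\le L'\le\bar L}(L')^{-3/16}\quad\text{if }L\le\bar L.
\end{equation}
The sum runs over powers of two, and $C_2$ is a universal constant independent of $L_0$. We take $L_0$ so large that the bound for $U$ is at most $1$. For $L\ge T/32$, the bound for $Y$ follows from \eqref{global}. Write $J_j=(-\infty,j-T)$, so that $J_j(t)=\{x_1<j-(T-t)\}$.

\emph{Step 1: the bound for $U(L)$.} Let $I=[T-2L,T-L]$ if $L<\bar L$, and $I=[0,T-L]$ if $L=\bar L$. Take $\tau=3L$ and $\ell=L/16$. For $k=0,1,2,3$ let $E_k=\cE(J_{L/2+k\ell},I)$.

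During $I$, these half-spaces stay upstream of the origin at distance at least $L/4$. So the second term of \eqref{slab} vanishes and $\kappa\lesssim L^{-1/2}$. The bounds for $Y$ at scales at least $4L$ give
\[
E_3\lesssim L,\qquad N\lesssim1,\qquad\sup_I(\alpha\kappa)^2\lesssim1,\qquad\Theta\lesssim L^{1/2}.
\]
The initial energy in each half-space is at most $U_*$, where $U_*=U(2L)\le1$ if $L<\bar L$ and $U_*=\frac12$ if $L=\bar L$. Lemma \ref{lem:slab} yields, for $k=0,1,2$,
\[
E_k\le U_*+CL^{-3/4}(1+E_{k+1})^{3/2}+CL^{-1/2}(1+E_{k+1})^{1/2}.
\]
Successively, $E_2\lesssim L^{3/4}$, then $E_1\lesssim L^{3/8}$, and then $U(L)\le E_0\le U_*+C_2L^{-3/16}$.

\emph{Step 2: the bound for $Y(L)$ when $L<T/32$.} Apply Lemma \ref{lem:slab} with $J=J_{2L}$, $\ell=L$, $I=[T-8L,T]$ and $\tau=8L$. The initial energy is at most $U(8L)\le1$. The bounds for $Y$ at scales at least $8L$ give $N\lesssim1$ and $X+\Theta\lesssim L$. Hence, for $L_0$ large,
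\[
Y(L)\le2\cE(J_{2L},I)\le2+16C_1L+CL^{3/4}\le128C_1L.
\]
This completes the induction.

Now let $t\ge T_0$ and let $L\ge L_0$ be any real number. Apply \eqref{ind} with some $T\in(t,t+1)$ as above and the power of two in $[2L,4L)$. This gives the first bound of the theorem with $M=512C_1$. The second bound follows from $U(L_0)\le1$ for almost every $t\geq T_0$, and then for every such $t$ by weak continuity.
\end{proof}

Theorem \ref{thm1} and \eqref{global} imply that
\begin{equation}\label{bbound}
\fb(T_0)\le C\qquad\text{and}\qquad\fb(0)<\infty.
\end{equation}

\section{Eventual regularity of the wake}\label{sec4}

The plane $\{x_1-t=c\}$ moves with the stream and crosses the origin at time $-c$. Define its \emph{age} at time $t$ by
\[
\age(c,t)=\min\big(t,(t+c)_+\big).
\]

To keep the constants independent of the data, we work either at large times or at large scales. Given $L_1\ge L_0$ and $T_1$, we call a pair $(r,t)$ \emph{late} if $r\ge L_1$ and $t+r^2\ge T_1$. Write $t^-=(t-4r^2)_+$. For any sufficiently large universal $L_1$, we can choose $T_1$ so that every late pair satisfies
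\begin{equation}\label{late}
\begin{gathered}
\fb(t^-)\le r^{1/10},\qquad\qquad\|w_0\|_{L^2}^2\le r^{1/10}\quad\text{if }t^-=0,\\
\int_{x_1<-L_0}|w(t')|^2\le r^{1/10}\quad\text{and}\quad\int_{x_1<2r}|w(t')|^2\le2Mr\qquad\text{for all }t'\ge t^-.
\end{gathered}
\end{equation}
Indeed, if $t^-\ge T_0$, this follows from Theorem \ref{thm1} and \eqref{bbound}. Otherwise $5r^2\ge T_1-T_0$. Taking $T_1$ large then makes $r^{1/10}$ exceed both $\fb(0)$ and $\|w_0\|_{L^2}^2+C_1T_0$, and we use \eqref{global} for $t'\le T_0$.

We first show that the energy per unit length stays bounded at scales above the square root of the age.

\begin{proposition}\label{prop:morrey}
There are universal constants $\theta\in(0,1)$, $M_1$ and $L_1$ with the following property. If $(r,t)$ is late and $\age(c,t)\le\theta r^2$, then
\[
\cE\big([c-r,c+r],[(t-\theta r^2)_+,t]\big)\le M_1r.
\]
\end{proposition}

\begin{proof}
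Let $M'=2(2M+1+4C_1)$. Suppose first that all positive times $t-\theta4^k$ are good, and that $r$ is a power of two. We prove the bound with constant $M'$ by downward induction on $r$. For very large $r$ it follows from \eqref{global}.

Assume that it holds at the scales $2r,4r,\dots$. Apply Lemma \ref{lem:slab} with $J=[c-r,c+r]$, $\ell=r$, $\tau=\theta r^2$ and $t_1=(t-\theta r^2)_+$. The inductive hypothesis and \eqref{late} give
\[
X\lesssim M'r,\qquad N\lesssim M',\qquad\Theta\lesssim r^{11/10}.
\]
If $t_1>0$, the assumption on the age gives $t_1+c\le0$, so $J^\ell(t_1)\subset\{x_1\le2r\}$. Whether or not $t_1>0$, \eqref{late} therefore bounds the initial energy by $(2M+1)r$. The second term of \eqref{slab} is at most $4C_1r$. Hence
\[
\cE(J,[t_1,t])\le\tfrac12M'r+C\theta^{1/4}(M')^{3/2}r+C(M')^{1/2}r^{3/5}.
\]
We choose $\theta$ small, and then $L_1$ large with $\theta L_1^2\ge1$. The right side is then at most $M'r$.

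For general $(r,t)$, apply this bound with the power of two in $[2r,4r)$ and a suitable time in $(t,t+1)$. This gives $M_1=4M'$.
\end{proof}

The next proposition is the main step. It improves the bound of Proposition \ref{prop:morrey} from large to small.

\begin{proposition}\label{prop:small}
For every $\eta>0$ there are $r_\eta$, depending only on $\eta$ and universal constants, and a time $t_\eta$, with the following property. If $r\ge r_\eta$, $t\ge\max(t_\eta,r^2)$ and $\age(c,t)\le2r^2$, then
\[
\int_{t-r^2}^t\int_{|x_1-t'-c|<r}|w|^2\,dx\,dt'\le\eta r^3.
\]
\end{proposition}

\begin{proof}
Fix a large $\Lambda\ge(3/\theta)^{1/2}$. Implicit constants will not depend on $\Lambda$. We write $o(1)$ for quantities that tend to zero as $r\to\infty$, at a rate depending only on $\Lambda$ and universal constants. Set
\[
\ell=\Lambda r,\qquad J_k=[c-k\ell,c+k\ell],\qquad t_0=(-c-20\ell)_+,\qquad t_2=t_0+3r^2.
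\]
If $t_0>0$, then $J_{10}$ is still upstream of the body at time $t_0$. In any case it has passed the body by time $t_0+40\ell$.

For $r$ large, the assumption on the age gives $t\le t_2$. In particular $t_0\ge t^-$, and $t^-=0$ if $t_0=0$. Since $t_\eta\le t_0+3r^2$, we may also take $r_\eta$ and $t_\eta$ so large that every pair $(r',t')$ with $r'\ge r^{5/8}$ and $t'\ge t_0$ is late, and so is $(r,t)$. By \eqref{late},
\begin{equation}\label{before}
\int_{J_{10}(t')}|w(t')|^2\le r^{1/10}\qquad\text{for }t^-\le t'\le t_0.
\end{equation}
Since $\age(c,t_2)\le3r^2\le\theta\ell^2$, Proposition \ref{prop:morrey} gives
\begin{equation}\label{big}
\cE\big([c-r',c+r'],[t_0,t_2]\big)\le M_1r'\qquad\text{for all }r'\ge\ell.
\end{equation}

\emph{Step 1: choice of a time.} The integral of $ds/s$ over $[r^{5/4},r^{3/2}]$ equals $\frac14\log r$. By \eqref{big}, there is $s$ in this interval such that $t_*=t_0+s$ is good and
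\begin{equation}\label{goodtime}
s\,\|\nabla w(t_*)\|_{L^2(J_{10}(t_*))}^2\lesssim\frac\ell{\log r}.
\end{equation}
Define $\lambda$ by $\lambda^2=s(\log r)^{1/3}$. Then $r^{5/8}\le\lambda\le r^{4/5}$ for large $r$. We claim that
\begin{equation}\label{claim}
\int_{J_8(t_*)}|w(t_*)|^2=o(1)\,\ell.
\end{equation}
To prove this we split $w(t_*)$ at frequency $\lambda^{-1}$.

Let $\psi(x_1-t')$ be a cutoff that equals $1$ on $J_9(t')$, vanishes off $J_{10}(t')$, and has gradient $O(\ell^{-1})$. The Gaussian decay of the heat kernel and \eqref{big} show that, for $t'\in[t_0,t_2]$ and $\mu\le2\lambda^2$,
\begin{equation}\label{tail}
\big\|e^{\mu\Delta}\big((1-\psi)w(t')\big)\big\|_{L^2(J_8(t'))}\lesssim\sum_{k\ge0}e^{-4^k\ell^2/(C\lambda^2)}(2^k\ell)^{1/2}=o(1).
\end{equation}

\emph{Step 2: high frequencies.} We have $\|f-e^{\lambda^2\Delta}f\|_{L^2}\le\lambda\|\nabla f\|_{L^2}$. Apply this to $f=\psi w(t_*)$ and use \eqref{big}, \eqref{goodtime} and \eqref{tail}. We obtain
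\[
\|w(t_*)-e^{\lambda^2\Delta}w(t_*)\|_{L^2(J_8(t_*))}^2\lesssim\ell(\log r)^{-2/3}+\lambda^2\ell^{-1}+1=o(1)\,\ell.
\]

\emph{Step 3: low frequencies.} Apply Lemma \ref{lem:duhamel} on $[t_0,t_*]$, and take the $L^2(J_8(t_*))$ norm of each term.

By \eqref{before} and \eqref{tail}, the heat flow of $w(t_0)$ has squared norm $O(r^{1/10})$.

Since $\varrho(x)\ge|(x_2,x_3)|$, we have $|\cL|+|\cR|\lesssim r^{1/10}(\lambda+|(x_2,x_3)|)^{-2}$. So these terms have squared norm $O(r^{1/5}\lambda^{-2}\ell)$.

For $\cN$, note that each $c'\in J_8$ has $\age(c',t_*)\le s\le\theta\lambda^2$ when $r$ is large. Proposition \ref{prop:morrey} therefore gives
\[
\int_{|x_1-t'-c'|<r'}|w(t')|^2\le M_1r'\qquad\text{for all }c'\in J_8,\ r'\ge\lambda,\ t'\in[t_0,t_*].
\]
Let $f_{t'}=(\lambda+|\cdot|)^{-4}*|w(t')|^2$. Summing over dyadic shells gives $f_{t'}\lesssim\lambda^{-3}$ on $J_8(t')$. The integral of the kernel over a plane at distance $d$ is $O((\lambda+d)^{-2})$, so the same summation gives $\int_{J_8(t')}f_{t'}\lesssim\ell\lambda^{-1}$. Hence $\|f_{t'}\|_{L^2(J_8(t'))}\lesssim\ell^{1/2}\lambda^{-2}$. By Minkowski's inequality,
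\[
\|\cN\|_{L^2(J_8(t_*))}^2\lesssim s^2\lambda^{-4}\ell=\ell(\log r)^{-2/3}.
\]
This proves \eqref{claim}.

\emph{Step 4: persistence of smallness.} Apply Lemma \ref{lem:slab} on $I=[t_*,t_2]$ with $\tau=3r^2$, first to $J_7$ and then to $J_6$. The second term of \eqref{slab} vanishes because $s>40\ell$. We have $N\lesssim1$ by \eqref{big}. By \eqref{late}, $\Theta\lesssim r^{1/10}\ell$ and $\alpha^2\le r^{1/10}$.

Write $\cE(J_k,I)=\epsilon_k\ell$, so that $\epsilon_8\lesssim1$. Then \eqref{slab} and \eqref{claim} give, for $k=7$ and $k=6$,
\[
\epsilon_k\lesssim\Lambda^{-2}\epsilon_{k+1}+\Lambda^{-1/2}\epsilon_{k+1}^{3/2}+\Lambda^{-2}\epsilon_{k+1}^{1/2}+o(1).
\]
Thus $\epsilon_7\lesssim\Lambda^{-1/2}+o(1)$ and $\epsilon_6\lesssim\Lambda^{-5/4}+o(1)$. In other words,
\begin{equation}\label{after}
\int_{J_6(t')}|w(t')|^2\lesssim\big(\Lambda^{-1/4}+o(1)\big)r\qquad\text{for }t'\in[t_*,t_2].
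\end{equation}

Finally, split $[t-r^2,t]$ at $t_0$ and $t_*$. Use \eqref{before}, \eqref{big} and \eqref{after} on the three pieces. The integral in the statement is at most
\[
r^{2+1/10}+Cr^{3/2}\ell+C\big(\Lambda^{-1/4}+o(1)\big)r^3.
\]
It remains to choose $\Lambda$ large and then $r_\eta$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $(x,t)$, and let $r=\min(\varrho(x),\sqrt t)$ and $c=x_1-t$. The definition of $\varrho$ gives $|x|\le\varrho(x)+\varrho(x)^2$. So $\age(c,t)\le2r^2$ when $r\ge1$. For $\sigma>0$ consider the moving cylinder
\[
\widetilde Q_\sigma=\{(y,t'):|y-x+(t-t')e_1|<\sigma,\ t-\sigma^2<t'<t\}.
\]
Let $\eta>0$, and assume that $r\ge r_\eta$ and that $t\geq2T_0$ is large.

Proposition \ref{prop:morrey} gives
\begin{equation}\label{morreyr}
\cE\big([c-r',c+r'],[t-r^2,t]\big)\lesssim r'\qquad\text{for all }r'\ge r.
\end{equation}
It follows that $\iint_{\widetilde Q_r}|w|^{10/3}\lesssim r^{5/3}$. Interpolating with Proposition \ref{prop:small}, we get
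\begin{equation}\label{L3}
r^{-2}\iint_{\widetilde Q_r}|w|^3\lesssim\eta^{1/4}.
\end{equation}

Let $\sigma=\gamma r$, where $\gamma\le\frac14$ will be a universal constant. We may assume that $\sigma\ge1$ and $r\geq20R_0$. On $\widetilde Q_\sigma$ we have $|y|\ge\varrho(x)-2\sigma\ge r/2$ and $t'\ge T_0$. So \eqref{bbound} and Lemma \ref{lem:p} give
\[
|\nabla q|\lesssim r^{-3},\qquad|p_1|\lesssim\beta^{1/2}r^{-2}\qquad\text{on }\widetilde Q_\sigma.
\]
Set $a=\nabla q$, $z=w-a$ and $\pi=P+\partial_1q+\frac12|\nabla q|^2$. In the frame moving with velocity $e_1$, the pair $(z,\pi)$ solves the system of Theorem \ref{thm:JS}. It also satisfies the local energy inequality for that system. Indeed, $a$ is smooth in space and absolutely continuous in time, so the product rule holds for $w\cdot a$ and $|a|^2$. Combining these two identities with \eqref{lei} gives the inequality for $z$.

Split $p_0$ into the part generated in the ball of radius $r$ about the axis of the cylinder and a remainder. The first part is controlled by \eqref{L3} and the Calder\'on-Zygmund theorem. By \eqref{morreyr}, the remainder is $O(r^{-2})$ on $\widetilde Q_\sigma$. Since $\int_{t-\sigma^2}^t\beta\lesssim\sigma^2$, we find
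\[
\sigma^{-2}\iint_{\widetilde Q_\sigma}|z|^3\lesssim\gamma^{-2}\eta^{1/4}+r^{-6},\qquad\sigma^{-2}\iint_{\widetilde Q_\sigma}|\pi|^{3/2}\lesssim\gamma^{-2}\eta^{1/4}+\gamma^3,\qquad\sigma\sup_{\widetilde Q_\sigma}|a|\lesssim r^{-2}.
\]
Fix $\gamma$ small. For $\eta$ small and $r$ large, Theorem \ref{thm:JS} applies to the solution rescaled to $Q_1$.

The rescaled field $z$ is then bounded in $C^\nu(Q_{1/2})$ by $C_0$, and its $L^3$ norm tends to zero as $\eta\to0$ and $r\to\infty$. By interpolation, so does its supremum on $Q_{1/2}$. The field $a$ is continuous in time, because $w$ is weakly continuous. Thus $|w(x,t)|\le\delta/r$, provided that $\eta$ is small and $r\ge R_\delta$. Taking $T_\delta\ge R_\delta^2$ completes the proof.
\end{proof}

\begin{remark}\label{rem:equi}
The H\"older bound also shows that the functions $w(\cdot,t)$ are equicontinuous on each compact subset of $\{\varrho\ge R_\delta\}$ for large $t$. By Serrin's theorem \cite{Serrin}, they are smooth in the interior of that region.
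\end{remark}

\section{Asymptotics in the far field}\label{sec5}

The function $\varrho$ is subadditive, and the set $\{\varrho<r\}$ has volume $O(r^4)$ for $r\ge1$. So the wake geometry behaves like a four-dimensional space. The kernel
\[
K(x)=\int_0^\infty\big(|x-se_1|+\sqrt s\big)^{-4}\,ds
\]
acts on it like a Riesz potential of order one. Estimates of the following kind are classical for the Oseen system \cite{Finn,Galdi}, and we include a short proof.

\begin{lemma}\label{lem:conv}
If $\varrho(x)\ge2$, then
\[
\int K(x-y)(1+\varrho(y))^{-k-1}\,dy\lesssim\begin{cases}\varrho(x)^{-k}&k=1,2,\\ \varrho(x)^{-3}\log\varrho(x)&k=3.\end{cases}
\]
\end{lemma}

\begin{proof}
We have $|x-se_1|+\sqrt s\ge\max(\varrho(x),|x_1-s|,\sqrt s)$. Therefore $K\lesssim\min(\varrho^{-3},\varrho^{-2})$. Also $|x|\le2\varrho(x)$ when $\varrho(x)\le1$. It follows that $\int_{\varrho<r}K\lesssim r$ for $r\ge1$.

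Let $r=\varrho(x)/2$. If $\varrho(x-y)<r$, then $\varrho(y)\ge r$ by subadditivity, so this region contributes $O(r^{-k})$. If $\varrho(y)<r$, then $K(x-y)\lesssim r^{-3}$. This region contributes $O(r^{-k})$ for $k<3$ and $O(r^{-3}\log 2r)$ for $k=3$. In the remaining region, Young's inequality bounds the integrand by $C\varrho(x-y)^{-4-k}+C\varrho(y)^{-4-k}$. Its integral there is $O(r^{-k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\delta>0$ be a small universal constant to be chosen. We may assume that $R_\delta\ge L_0$. Let $\cD=\{\varrho\ge R_\delta\}$. Define
\[
h(x)=\limsup_{t\to\infty}|w(x,t)|\quad\text{on }\cD,\qquad h=0\quad\text{elsewhere}.
\]
By Theorem \ref{thm2}, $h\le\delta/\varrho$. We write $C_\delta$ for constants that may also depend on $\delta$.

Fix $x$ with $\varrho(x)\ge4R_\delta^2$. Apply Lemma \ref{lem:duhamel} with $t_1=t/2$ for large $t$, and let $\lambda\to0$. The left side tends to $w(x,t)$. By \eqref{global}, the heat flow of $w(t/2)$ is $O(t^{-3/4}\|w(t/2)\|_{L^2})$, which tends to zero as $t\to\infty$. By \eqref{bbound}, $|\cL|\lesssim\varrho(x)^{-2}$ and $|\cR|\lesssim\varrho(x)^{-3}$.

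We split the bound for $\cN$ according to whether $y\in\cD$. The complement of $\cD$ lies in the ball of radius $2R_\delta^2\le\varrho(x)/2$. By Theorem \ref{thm1}, it contributes at most $C_\delta K(x)\le C_\delta\varrho(x)^{-3}$. For $y\in\cD$ and $s\le t/2$, Theorem \ref{thm2} gives
\[
|w(y,t-s)|^2\le\min\big(|w(y,t-s)|^2,\delta^2\varrho(y)^{-2}\big)+2\delta^2t^{-1}.
\]
The last term contributes $O(t^{-1/2})$. The first term has an integrable majorant by Lemma \ref{lem:conv}, so Fatou's lemma applies to its upper limit. We conclude that
\begin{equation}\label{fatou}
\limsup_{t\to\infty}\Big|w(x,t)-\int_0^{t/2}G(x-se_1,s)F(t-s)\,ds\Big|\le C_\delta\varrho(x)^{-3}+C\,(K*h^2)(x).
\end{equation}

Where $R_\delta\le\varrho\le4R_\delta^2$, the bound $h\le\delta/\varrho$ already gives $h\le C_\delta\varrho^{-2}$. Hence, on all of $\cD$,
\[
h\le C_\delta\varrho^{-2}+C\delta\,K*(h/\varrho).
\]
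Suppose that $h\le A_n\varrho^{-2}+B_n\varrho^{-1}$ on $\cD$. This holds with $A_0=0$ and $B_0=\delta$. By Lemma \ref{lem:conv}, it then holds with
\[
A_{n+1}=C_\delta+C_3\delta A_n,\qquad B_{n+1}=C_3\delta B_n,
\]
where $C_3$ does not depend on $\delta$. Choose $\delta=1/(2C_3)$ and let $n\to\infty$. We obtain $h\le C\varrho^{-2}$ with a universal constant.

Choose $R$ so that $|x|\ge R$ implies $\varrho(x)\ge4R_\delta^2$. By Remark \ref{rem:equi}, we have $(|w(\cdot,t)|-C\varrho^{-2})_+\to0$ uniformly on compact subsets of $\{|x|\ge R\}$. By Theorem \ref{thm2}, $|w(x,t)|$ is uniformly small when both $|x|$ and $t$ are large. This proves \eqref{main}.

Now insert $h^2\lesssim(1+\varrho)^{-4}$ into \eqref{fatou} and use Lemma \ref{lem:conv} with $k=3$. For fixed $x$, the integral of $G(x-se_1,s)F(t-s)$ over $t/2<s<t$ is $O(\fb(0)t^{-2})$. This proves \eqref{expansion}. Finally, \eqref{ab} gives $|F|^2\lesssim(1+\alpha)^2\beta$, so the bound on $F$ follows from \eqref{bbound}.
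\end{proof}

\end{document}
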